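\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\im}{Im}
\setlist[enumerate]{label=(\roman*)}

\begin{document}
\title[Classical Schottky uniformization in genus 3]{Classical Schottky uniformization of genus 3 Riemann surfaces via degeneration to nodal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact Riemann surface of genus 3 is uniformized by a classical Schottky group, that is, by a group whose generators pair six disjoint round discs. The proof degenerates the surface to a nodal curve and carries a system of disjoint discs back from the limit. Along the way we show that every surface of genus 2 has a classical uniformization in which all primitive elements have translation length greater than $5.25$ and the limit set has Hausdorff dimension less than $1/3$.
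\end{abstract}
\maketitle

\section{Introduction}

By Koebe's retrosection theorem, every compact Riemann surface of genus $g\ge1$ is uniformized by a Schottky group, i.e.\ by a group whose generators pair $2g$ disjoint Jordan curves. The group is called classical if the curves can be taken to be circles. Non-classical groups exist in every rank $g\ge2$~\cite{Marden}. However, a surface has infinitely many Schottky uniformizations, and the classical Schottky uniformization conjecture asserts that one of them is classical. The question is tentatively attributed to Bers in~\cite{Hidalgo17}, where more of its history can be found.

The answer is known to be positive for surfaces that have an anticonformal involution with fixed points (Koebe), and for surfaces with $g$ disjoint, homologically independent and sufficiently short loops (McMullen); see~\cite[Remark~5]{Hidalgo26}. The result closest to ours is due to Williams~\cite{Williams}, who used collars around short curves to prove the conjecture for $g=2$. Two preprints address arbitrary genus. Hidalgo~\cite{Hidalgo17} argues that the conjecture holds on a dense open subset of the moduli space. Hou~\cite{Hou16} announces that every surface has a Schottky uniformization with limit set of dimension less than one, which together with~\cite{Hou23} would imply the conjecture. To our knowledge this announcement has not been published, and later papers~\cite{Baune,Hidalgo26} treat the question as open. We use none of these results.

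The link between disjoint discs and reduced period matrices is suggested by Smirnov's work~\cite{Smirnov} on the computation of Kleinian functions in genus 2. He encloses the six branch points in three disjoint discs and shows that this configuration survives Richelot's construction. Iterating the construction doubles the period matrix at each step and leads to a nodal curve, where everything is explicit, and from there one returns to the given curve. He also shows that the discs force the imaginary part of the period matrix to be reduced in a suitable sense. Our genus 2 argument is similar, but concerns the discs of a Schottky group, with the last implication reversed: a reduction condition on the period matrix forces the discs to survive on the way back from the degenerate curve. It uses continuous deformations rather than isogenies.

The main result of this work (Theorem~\ref{thGenusThree}) is that \emph{every compact Riemann surface of genus $3$ is uniformized by a classical Schottky group}. We first obtain a uniformization of every genus 2 surface with wide gaps between the discs and with limit set of dimension less than $1/3$ (Theorem~\ref{thGenusTwo}). Then we pinch a systole of the genus 3 surface and apply this theorem to the limit. Harnack's inequality shows that the gaps shrink only slightly when the node is opened again, and an area estimate shows that they can accommodate two more discs. We make no claim about $g\ge4$.

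Section~\ref{sec:Prelim} fixes the notation and lists the known facts that we need. Section~\ref{sec:Two} treats genus 2. In Section~\ref{sec:Degen} we degenerate a surface of genus 3, and in Section~\ref{sec:Three} we construct the six discs.

\section{Preliminaries}\label{sec:Prelim}

\subsection{Schottky groups}
By a \emph{disc} we mean a closed round disc in the Riemann sphere. Let $D_1,D_1',\dots,D_g,D_g'$ be disjoint closed Jordan domains, and let $h_j$ be a M\"obius transformation that maps the complement of $D_j'$ onto the interior of $D_j$. The group $\Gamma=\langle h_1,\dots,h_g\rangle$ is called a \emph{Schottky group}. It is free on the $h_j$, and its non-trivial elements are loxodromic. The complement of the interiors of the $2g$ domains is called the \emph{tile}. Its translates have disjoint interiors and cover the complement $\Omega(\Gamma)$ of the limit set $\Lambda(\Gamma)$, and $\Gamma$ is said to uniformize the surface $\Omega(\Gamma)/\Gamma$. If all the domains are discs, we call them a \emph{system of discs} for $\Gamma$. The group is \emph{classical} if it has a system of discs with respect to some basis.

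A \emph{cut system} on a surface of genus $g$ is a family of $g$ disjoint simple closed curves with connected complement. Every cut system is the image of the boundary of the tile of a Schottky group uniformizing the surface. This group and its basis are unique up to conjugation once the curves are ordered and oriented, and for a fixed cut system they depend holomorphically on the point of Teichm\"uller space~\cite{Bers}.

Let $h$ be loxodromic with multiplier $k$, $|k|>1$. Its translation length is $\ell(h)=\log|k|$, and $|\tr h|\ge2\sinh(\ell(h)/2)$. If $\alpha,\beta$ are the fixed points of $h$, put $w=(z-\alpha)/(z-\beta)$. The circles $|w|=\mathrm{const}$ are the \emph{level circles} of $h$. The \emph{$h$-width} of a set is the oscillation of $\log|w|$ on it, and the \emph{$h$-area} is the area in the metric $|dw/w|$. A set that is disjoint from its images under the non-trivial powers of $h$ has $h$-area at most $2\pi\ell(h)$.

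An element of $\Gamma$ is \emph{primitive} if it belongs to a basis. We put
\[
\lambda(\Gamma)=\min\{\ell(h): h\in\Gamma\text{ is primitive}\}.
\]
The minimum exists because only finitely many conjugacy classes have length below a given bound. A $K$-quasiconformal conjugation changes each length by a factor of at most $K$, so $\lambda$ is continuous on Teichm\"uller space.

\subsection{Period matrices of genus 2}
Fix a cut system on the reference surface of genus 2 and a symplectic basis whose $a$-cycles are the curves of this system. Each point of Teichm\"uller space then has a Schottky group $H$ and a period matrix $\tau$ in the Siegel half-space $\mathfrak H_2$. We write $Y_\tau(m)=2\pi\, m^T(\im\tau)m$.

\begin{proposition}\label{propPeriods}
The following facts are known.
\begin{enumerate}
\item\label{Peri} The period map is a covering of $\mathfrak H_2\setminus Z$, where $Z$ is a proper closed analytic subset. Surfaces with the same period matrix are isomorphic.
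\item\label{Perii} Every surface of genus $2$ has a period matrix $\tau$ with $Y_\tau(m)\ge\pi\sqrt3>5.44$ for all non-zero $m\in\ZZ^2$.
\item\label{Periii} If the curves of the cut system are the cores of disjoint annuli conformal to $\{1<|z|<e^{L}\}$, then $\lambda(H)\ge L$ and $Y_\tau(m)\ge L\,m^Tm$.
\item\label{Periv} Suppose that $\dim\Lambda(H)<1$ and that $\gamma(z)=kz$ is a primitive element of $H$. Then the class $m\in\ZZ^2\setminus\{0\}$ of $\gamma$ in the abelianization of $H$ satisfies
\[
Y_\tau(m)\le\ell(\gamma)+\sum_h\left|\log\left|\frac{h(0)}{h(\infty)}\right|\right|,
\]
where $h$ runs over the non-trivial double cosets in $\langle\gamma\rangle\backslash H/\langle\gamma\rangle$.
\end{enumerate}
\end{proposition}

For \ref{Peri} see~\cite{Mess}. Statement~\ref{Perii} is Siegel's reduction~\cite[\S~V.4]{Igusa}, and~\ref{Periii} is the length--area inequality. Statement~\ref{Periv} follows from Schottky's formula for the periods~\cite[Chapter~5]{BBEIM}, which applies because the exponent of convergence of $H$ equals $\dim\Lambda(H)$~\cite{Sullivan}.

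\section{Systems of discs in genus 2}\label{sec:Two}

\begin{theorem}\label{thGenusTwo}
Every compact Riemann surface of genus $2$ is uniformized by a classical Schottky group $H$ with $\lambda(H)>5.25$ and $\dim\Lambda(H)<1/3$.
\end{theorem}

The proof rests on an explicit description of the groups for which $\lambda$ is large. The same description will be needed in Section~\ref{sec:Three}. (That two-generator groups of dimension at most $1/3$ are classical is also shown in~\cite{Hou26}.)

\subsection{Groups with long primitive elements}\label{subsec:Long}
In this subsection $H$ is a Schottky group of rank 2 with $\ell:=\lambda(H)\ge4.9$. We choose a basis $\gamma,A$ with $\ell(\gamma)=\ell$ and a coordinate in which $\gamma(z)=kz$, $|k|=e^\ell$. For $x,y\in\CC^*$ let
\[
\zeta_x(z)=\frac{z-x}{z+x},\qquad S(x,y)=\left|\sinh\left(\tfrac12\log\tfrac xy\right)\right|.
\]

\begin{lemma}\label{lemDiscs}
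There are $P,P',q\in\CC^*$ with the following properties. Here $\sigma=|q|^{1/2}$, the points $k^jP$ and $k^jP'$, $j\in\ZZ$, are called centres, and for a centre $x$ we put
\[
D_x=\{|\zeta_x|\le\sigma\},\qquad Q_x=\{|\zeta_x|\le0.21\sigma\}.
\]
\begin{enumerate}
\item\label{Di} $\zeta_P(Az)\,\zeta_{P'}(z)=q$. Replacing $A$ by $\gamma^iA\gamma^j$ replaces $(P,P',q)$ by $(k^iP,k^{-j}P',q)$.
\item\label{Dii} $\sigma\le0.166$, and $\sigma\le0.149$ if $\ell\ge5.25$. Any two of the centres satisfy $S(x,y)\ge11\sigma$.
\item\label{Diii} The discs $D_x$ are disjoint. The function $\bigl|\log|z/x|\bigr|$ is at most $0.336$ on $D_x$ and at most $0.07$ on $Q_x$.
\item\label{Div} $A$ maps $0$, $\infty$ and every $Q_x$ with $x\ne P'$ into $Q_P$. The same holds for $A^{-1}$ with $P$ and $P'$ interchanged. In particular, the fixed points of $A$ lie in $Q_P$ and $Q_{P'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
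Write $A(z)=(az+b)/(cz+d)$ with $ad-bc=1$. The elements $\gamma$ and $A\gamma A^{-1}$ have no common fixed point, so $abcd\ne0$. Let $q$ be a root of $(1+q)^2=4ad\,q$ with $|q|\le1$. Then $q\ne0,\pm1$, and we put
\[
P=\frac ac\cdot\frac{1-q}{1+q},\qquad P'=-\frac dc\cdot\frac{1-q}{1+q}.
\]
The identity in~\ref{Di} holds at the three points $z=\infty,0,-d/c$, hence everywhere. The transformation rule follows since $ad$ does not change when $A$ is replaced by $\gamma^iA\gamma^j$.

From $a/d=-P/P'$ we get $|\tr A|=|1+q|\,S(P,P')/\sigma$. All elements $\gamma^iA\gamma^j$ are primitive, and therefore
\begin{equation}\label{eqTrace}
S(k^iP,k^jP')\ge2\sinh(\ell/2)\,\frac{\sigma}{1+\sigma^2}\qquad(i,j\in\ZZ).
\end{equation}
For a suitable $j$ we have $\bigl|\log|P/k^jP'|\bigr|\le\ell/2$, and then $S(P,k^jP')\le\cosh(\ell/4)$. Hence $\sigma/(1+\sigma^2)\le1/(4\sinh(\ell/4))$. The right-hand side is below $0.1608$ for $\ell\ge4.9$ and below $0.1451$ for $\ell\ge5.25$, which gives the bounds for $\sigma$. Since $\sinh(\ell/2)>5.75$, the right-hand side of~\eqref{eqTrace} exceeds $11\sigma$. For two centres of the same family $S(x,y)\ge\sinh(\ell/2)>11\sigma$. This proves~\ref{Dii}.

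Let $x\ne y$ be centres, and let $\mathsf s,\mathsf c$ be the hyperbolic sine and cosine of $\frac12\log(x/y)$. Then
\begin{equation}\label{eqChange}
\zeta_y=\frac{\mathsf s+\mathsf c\,\zeta_x}{\mathsf c+\mathsf s\,\zeta_x},\qquad
\sigma\left|\frac{\mathsf c}{\mathsf s}\right|\le\sqrt{\sigma^2+11^{-2}}\le0.19.
\end{equation}
Consequently, for $0<\mu\le1$, the inequality $|\zeta_x|\le\mu\sigma$ implies
\[
|\zeta_y|\ge\frac{1-0.19\mu}{0.19+0.028\mu}\,\sigma.
\]
For $\mu=1$ this shows that $D_x\cap D_y=\emptyset$. For $\mu=0.21$ it gives $|\zeta_y|\ge4.9\sigma>\sigma/0.21$ on $Q_x$. Together with~\ref{Di} and $|\zeta_y(0)|=|\zeta_y(\infty)|=1$ this proves~\ref{Div}. The remaining bounds in~\ref{Diii} follow from $\bigl|\log|z/x|\bigr|\le2\artanh|\zeta_x|$.
\end{proof}

By~\ref{Di}, $A$ maps the complement of $D_{P'}$ onto the interior of $D_P$. It follows that the set
\begin{equation}\label{eqF}
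F=\CC^*\setminus\bigcup_xD_x
\end{equation}
is disjoint from $hF$ for all $h\in H\setminus\langle\gamma\rangle$. Suppose that the circle $|z|=e^u$ lies in $F$. After replacing $A$ by some $\gamma^iA\gamma^j$ we may assume that $P$ and $P'$ lie between this circle and its image under $\gamma$. Then
\begin{equation}\label{eqSystem}
G=\{|z|\le e^u\},\quad G'=\{|z|\ge e^{u+\ell}\}\cup\{\infty\},\quad D_P,\quad D_{P'}
\end{equation}
is a system of discs for $H$. Such a circle exists because $4\cdot0.336<\ell$, so $H$ is classical.

\begin{lemma}\label{lemSeries}
We have $\dim\Lambda(H)<1/3$. If $\ell=5.25$, then the sum in Proposition~\ref{propPeriods}~\ref{Periv} is less than $0.184$.
\end{lemma}
\begin{proof}
We use Schottky's method of summing over words. All lengths and derivatives are measured in the metric $|dz/z|=2|d\zeta_x|/|1-\zeta_x^2|$, in which $\gamma$ is an isometry. Let $z\in Q_x$ with $x\ne P'$, and put $\xi=\zeta_{P'}(z)$. By Lemma~\ref{lemDiscs}~\ref{Di} and~\eqref{eqChange} with $y=P'$, the derivative of $A$ at $z$ equals
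\[
\frac{\sigma^2|1-\xi^2|}{|\xi|^2\,|1-\zeta_P(Az)^2|}
=\frac{\sigma^2|1-\zeta_x(z)^2|}{|\mathsf s+\mathsf c\,\zeta_x(z)|^2\,|1-\zeta_P(Az)^2|}
\le\frac{1.09\,\sigma^2}{S(x,P')^2}.
\]
Here we used $|\mathsf s+\mathsf c\,\zeta_x|\ge0.96|\mathsf s|$ and $0.21\sigma\le0.035$.

Two of the centres $k^jP$ may be close to $P'$, and for them we use $S(x,P')\ge11\sigma$. The other centres $x\ne P'$ form groups of four, indexed by $n\ge1$, in which $\bigl|\log|x/P'|\bigr|\ge n\ell$ and hence $S(x,P')\ge5.75\,e^{2.45(n-1)}$. Thus for $p>0$
\[
\sum_{x\ne P'}\left(\frac{1.09\,\sigma^2}{S(x,P')^2}\right)^p\le\kappa(p):=1.09^p\left(2\cdot11^{-2p}+\frac{4\cdot0.029^{2p}}{1-e^{-4.9p}}\right).
\]
The same estimates hold for $A^{-1}$. One computes $\kappa(1)<0.03$ and $\kappa(1/3)<0.91$.

The non-trivial double cosets are represented, once each, by the words
\[
W=A^{e_1}\gamma^{j_1}A^{e_2}\cdots\gamma^{j_{n-1}}A^{e_n},\qquad e_i=\pm1,\quad j_i\ne0\text{ if }e_{i+1}=-e_i.
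\]
We call $n$ the order of $W$. Write $W=\widetilde WA^{e_n}$, put $Q^{1}=Q_P$ and $Q^{-1}=Q_{P'}$, and let $\|W\|$ be the maximum of the derivative of $\widetilde W$ on $Q^{e_n}$. Lemma~\ref{lemDiscs}~\ref{Div} and induction on $n$ give
\begin{equation}\label{eqWords}
\sum_{W\text{ of order }n}\|W\|^p\le2\kappa(p)^{n-1}.
\end{equation}

For each $n$ the sets $\widetilde W(Q^{e_n})$ and their translates by powers of $\gamma$ cover all limit points outside the orbits of $0$ and $\infty$. The diameter of $\widetilde W(Q^{e_n})$ is at most $\|W\|$. So $\dim\Lambda(H)\le p$ whenever $\kappa(p)<1$, and this holds for some $p<1/3$.

The points $A(0)$ and $A(\infty)$ are joined in $Q_P$ by the arc $\zeta_P\in[-q,q]$, whose length is at most $4\artanh\sigma^2$. The same is true for $A^{-1}$. Hence $\bigl|\log|W(0)/W(\infty)|\bigr|\le4\|W\|\artanh\sigma^2$. For $\ell=5.25$ we conclude from~\eqref{eqWords} that the sum in question is at most $8\artanh(0.149^2)/0.97<0.184$.
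\end{proof}

\subsection{Deformation of the period matrix}

\begin{proof}[Proof of Theorem~\ref{thGenusTwo}]
Consider the open convex set
\[
\mathfrak R=\{\tau\in\mathfrak H_2: Y_\tau(m)>5.44\text{ for all }m\in\ZZ^2\setminus\{0\}\}.
\]
By Proposition~\ref{propPeriods}~\ref{Perii} the given surface $X$ has a period matrix $\tau\in\mathfrak R\setminus Z$. Take also a nearly degenerate marked surface $X_*$ that satisfies the hypothesis of Proposition~\ref{propPeriods}~\ref{Periii} with $L=6$. Its period matrix $\tau_*$ lies in $\mathfrak R\setminus Z$, and its Schottky group has $\lambda\ge6$.

The set $\mathfrak R\setminus Z$ is path connected. Join $\tau_*$ to $\tau$ by a path in it and lift this path to Teichm\"uller space, starting at $X_*$. The lift ends at a surface isomorphic to $X$. If $\lambda=5.25$ at some point of the lift, then Lemma~\ref{lemSeries} and Proposition~\ref{propPeriods}~\ref{Periv} give a non-zero $m$ with $Y(m)<5.434$ at this point. This contradicts the definition of $\mathfrak R$. By continuity, $\lambda>5.25$ at the end of the path. The other assertions were proved in Subsection~\ref{subsec:Long}.
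\end{proof}

\section{Degeneration of a surface of genus 3}\label{sec:Degen}

From now on
\[
\rho=0.185,\qquad R=\{\zeta\in\CC:\rho\le|\zeta|\le1/\rho\}.
\]
An embedding of $R$ means an injective holomorphic map defined in a neighbourhood of $R$. The circle $|\zeta|=1$ is called the core.

\begin{proposition}\label{propMarking}
Let $X$ be a compact Riemann surface of genus $3$. There are an embedding of $R$ into $X$ and a cut system $\alpha_1,\alpha_2,\alpha_3$, with Schottky generators $h_1,h_2,h_3$, such that $\alpha_1$ and $\alpha_2$ miss $R$, the group $H=\langle h_1,h_2\rangle$ satisfies $\lambda(H)\ge4.9$, and one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item\label{caseA} The curve $\alpha_3$ is the core of $R$.
\item\label{caseB} The annulus $R$ separates $\alpha_3$ from $\alpha_1\cup\alpha_2$, and $\ell(h_3)\ge4.9$.
\end{enumerate}
\end{proposition}

The annulus will be a collar of a systole. The estimate of its width is of the type used by Buser and Sarnak~\cite{BuserSarnak}.

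\begin{lemma}\label{lemCollar}
Every compact Riemann surface of genus $3$ admits an embedding of $R$ whose core is not contractible.
\end{lemma}
\begin{proof}
Let $\beta$ be a shortest closed geodesic of the hyperbolic metric, and let $4x$ be its length. Bavard~\cite{Bavard} proved that the radius $r$ of an embedded open metric disc in a closed hyperbolic surface of genus $g$ satisfies $\cosh r\le1/(2\sin\frac{\pi}{12g-6})$. Discs of radius $2x$ are embedded, so $x\le x_0$, where $\cosh2x_0=1/(2\sin\frac\pi{30})$, i.e.\ $x_0=1.12359\ldots$

Let $2w$ be the least distance between two different lifts of $\beta$ to the hyperbolic plane, attained for $\beta_0$ and $\beta_1$. Then the open collar of half-width $w$ around $\beta$ is embedded. Some deck transformation taking $\beta_0$ to $\beta_1$ is the composition of a translation by $s\le2x$ along $\beta_0$, possibly a half-turn about the foot of the common perpendicular, and a translation by $2w$ along this perpendicular. The absolute value of its half-trace is $\cosh w\cosh(s/2)$ or $\sinh w\sinh(s/2)$, and it is at least $\cosh2x$. Therefore $\cosh w\ge\cosh2x/\cosh x$.

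The collar is conformal to $\{1<|z|<e^L\}$ with
\[
L=\frac{\pi}{x}\arccos\frac1{\cosh w}\ge\frac{\pi\theta(x)}x,\qquad\theta(x)=\arccos\frac{\cosh x}{\cosh2x}.
\]
We have $\theta(0)=0$ and $\theta'(x)=(C+2)/(C\sqrt{2C+1})$, where $C=\cosh2x$. So $\theta$ is concave and $\theta(x)/x$ decreases. Since $\theta(x_0)=1.20734\ldots$, we obtain $L>3.3757>3.3748>2\log(1/\rho)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propMarking}]
Embed $R$ by Lemma~\ref{lemCollar} and cut $X$ along the core. Use the coordinates $v_1=\rho\zeta$ and $v_2=\rho/\zeta$ on the outer and inner halves of $R$, and fill in the two holes so that these coordinates range over closed unit discs $V_1,V_2$. Denote the resulting closed surface by $X_0$. For $0<|t|<1$ let $X_t$ be obtained from $X_0$ by removing the sets $|v_j|\le|t|$ and identifying points with $v_1v_2=t$. Then $X_{\rho^2}=X$, and $X_0$ is the normalization of the nodal limit of this family.

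If the core does not separate $X$, then $X_0$ has genus 2. Let $\alpha_1,\alpha_2$ be a cut system on $X_0$ that defines the group of Theorem~\ref{thGenusTwo}, moved off $V_1\cup V_2$ by an isotopy. Let $\alpha_3$ be the core of the neck. If the core separates $X$, then $X_0$ consists of a surface of genus 2 and a torus. We choose $\alpha_1,\alpha_2$ on the first component as before. The torus is $\CC^*/\langle z\mapsto kz\rangle$ with $\log|k|\ge\pi\sqrt3>5.25$, and we let $\alpha_3$ be the corresponding cut, again missing $V_1\cup V_2$. In both cases $\alpha_1,\alpha_2,\alpha_3$ is a cut system on every $X_t$. Denote its Schottky group by $\Gamma_t$.

Let $H_0$ be the chosen Schottky group of one component of $X_0$. It is identified with the subgroup of $\Gamma_t$ generated by the corresponding generators, and we write $h\mapsto h_t$ for this identification. The function $t\mapsto\ell(h_t)$, for $h\ne1$, is positive and harmonic in the punctured unit disc. Indeed, the multiplier of $h_t$ is locally holomorphic in $t$. It is single-valued because the monodromy of the family is a Dehn twist about the neck, which is disjoint from the loops representing $H_0$.

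We claim that $\ell(h_t)\to\ell(h)$ as $t\to0$. Let $\Omega_t$ be $\Omega(H_0)$ with the preimages of the sets $|v_j|\le|t|^{1/2}$ removed. We may assume that $\infty\in\Omega_t$ for all $t$. The inclusion of $\Omega_t/H_0$ into $X_t$ lifts to a univalent map $f_t:\Omega_t\to\Omega(\Gamma_t)$ with $f_t\circ h=h_t\circ f_t$. Conjugate $\Gamma_t$ so that $f_t(z)=z+O(1/z)$ at infinity. These maps form a normal family. Any limit $f$ as $t\to0$ is univalent outside a compact set consisting of $\Lambda(H_0)$ and countably many points. This set has zero length, since $\dim\Lambda(H_0)<1/3$. The function $f(z)-z$ is bounded, so it vanishes by Painlev\'e's removability theorem. Hence $f_t\to\mathrm{id}$ and $h_t\to h$, as claimed.

Thus $\ell(h_t)$ extends to a positive harmonic function in the whole disc, and Harnack's inequality gives
\[
\ell(h_{\rho^2})\ge\frac{1-\rho^2}{1+\rho^2}\,\ell(h)\ge0.9338\,\ell(h).
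\]
It remains to apply this to all primitive $h\in H_0$ and to note that $0.9338\cdot5.25>4.9$.
\end{proof}

\section{Systems of discs in genus 3}\label{sec:Three}

\begin{theorem}\label{thGenusThree}
Every compact Riemann surface of genus $3$ is uniformized by a classical Schottky group.
\end{theorem}

We shall show that the group of Proposition~\ref{propMarking} is classical. First we replace the core of $R$ by a circle. Then we choose the discs of $H$ so that they avoid this circle.

\subsection{Circles in an annulus}
Put $\varepsilon=0.16$. Solynin~\cite{Solynin} proved that a ring domain conformal to $\{1<|z|<e^L\}$ with $L>\pi/2$ contains a circle separating its boundary components. We need a circle that is also close to the core. The kernel estimate in the next proof is a weak form of the Bergman--Schiffer inequalities~\cite{BergmanSchiffer}.

\begin{lemma}\label{lemCircle}
Let $\psi$ be an embedding of $R$ into the Riemann sphere. Then the ring $\psi(\{e^{-\varepsilon}<|\zeta|<e^\varepsilon\})$ contains a circle that separates its two boundary curves.
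\end{lemma}
\begin{proof}
Regard the sphere as the unit sphere of $\RR^3$. If the convex hulls of the two curves are disjoint, then a separating plane cuts out the required circle. Suppose that the hulls meet. By the theorems of Carath\'eodory and Kirchberger, this already happens for five of the points. A point of the sphere is not in the hull of other points of the sphere. So a chord with ends $z_1,z_2$ on one curve meets the hull of the other curve.

Apply a M\"obius transformation taking $z_1,z_2$ to $0,\infty$. The other curve is then not contained in an open half-plane with $0$ on its boundary. Being connected, it contains points $z_3,z_4$ with $z_3/z_4<0$. Thus the cross-ratio
\[
[z_1,z_2;z_3,z_4]=\frac{(z_1-z_3)(z_2-z_4)}{(z_1-z_4)(z_2-z_3)}
\]
is negative. It is symmetric in the two pairs, so we may assume that $z_j=\psi(\zeta_j)$ with $|\zeta_1|=|\zeta_2|=e^{-\varepsilon}$ and $|\zeta_3|=|\zeta_4|=e^\varepsilon$. We show that this is impossible.

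The map $\zeta\mapsto(\zeta-\zeta_3)/(\zeta-\zeta_4)$ takes $\{|\zeta|<e^\varepsilon\}$ to a half-plane with $0$ on its boundary. It takes $\{|\zeta|\le e^{-\varepsilon}\}$ to a hyperbolic disc of radius $2\artanh e^{-2\varepsilon}$ in this half-plane. Such a disc is seen from $0$ under an angle of at most $4\arctan e^{-2\varepsilon}$. Hence
\begin{equation}\label{eqRound}
\bigl|\arg[\zeta_1,\zeta_2;\zeta_3,\zeta_4]\bigr|\le4\arctan e^{-2\varepsilon}<\pi-0.62.
\end{equation}

Now normalize $\psi$ so that $\infty$ lies in the complementary component of $\psi(R)$ adjacent to $\psi(\{|\zeta|=1/\rho\})$. Then
\[
\Phi(\zeta,\xi)=\log\frac{\psi(\zeta)-\psi(\xi)}{\zeta-\xi}=\sum_{m,n\in\ZZ}c_{mn}\zeta^m\xi^n
\]
is single-valued and holomorphic near $R\times R$, and
\[
\partial_\zeta\partial_\xi\Phi=\frac{\psi'(\zeta)\psi'(\xi)}{(\psi(\zeta)-\psi(\xi))^2}-\frac1{(\zeta-\xi)^2}.
\]
The Beurling transform is an isometry of $L^2(\CC)$. So each of the two kernels on the right, taken as a principal value, defines a bilinear form of norm at most $\pi$ on $L^2(R)$. For the first kernel this follows by the substitution $z=\psi(\zeta)$, which does not affect principal values. The functions $n\zeta^{n-1}$, $n\ne0$, are orthogonal in $L^2(R)$, with squared norms $N_n=\pi|n|(\rho^{-2|n|}-\rho^{2|n|})$. Testing the form on their complex conjugates gives
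\[
\Bigl|\sum_{m,n\ne0}c_{mn}x_my_n\Bigr|\le2\pi\Bigl(\sum_{m\ne0}\frac{|x_m|^2}{N_m}\Bigr)^{1/2}\Bigl(\sum_{n\ne0}\frac{|y_n|^2}{N_n}\Bigr)^{1/2}.
\]
Take $x_m=\zeta_1^m-\zeta_2^m$ and $y_n=\zeta_3^n-\zeta_4^n$. The sum on the left is then a logarithm of $[z_1,z_2;z_3,z_4]/[\zeta_1,\zeta_2;\zeta_3,\zeta_4]$, and the right-hand side is at most
\[
16\sum_{n\ge1}\frac{\cosh2n\varepsilon}{n(\rho^{-2n}-\rho^{2n})}<16\,(0.03604+0.00071+0.00003)<0.59.
\]
In view of~\eqref{eqRound}, the cross-ratio $[z_1,z_2;z_3,z_4]$ is not negative.
\end{proof}

\begin{definition}
Let $\psi$ be an embedding of $R$ into the sphere. Let $U$ be the open Jordan domain that is bounded by $\psi(\{|\zeta|=1/\rho\})$ and contains the image of the core. Let $E\subset U$ be the closed Jordan domain bounded by $\psi(\{|\zeta|=e^\varepsilon\})$. We call $(U,E)$ the \emph{collared pair} of $\psi$.
\end{definition}

M\"obius transformations take collared pairs to collared pairs.

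\begin{lemma}\label{lemWidth}
Let $(U,E)$ be a collared pair, and let $h$ be a loxodromic transformation with no fixed point in $\overline U$. If $U$ has $h$-area $\pi a$, then the $h$-width of $E$ is at most $2\eta\sqrt a$, where $\eta=0.226$.
\end{lemma}
\begin{proof}
Let $w$ be the coordinate associated with $h$ in Section~\ref{sec:Prelim}. A branch of $\log w$ is univalent on $\overline U$. Write $\log w(\psi(\zeta))=\sum b_n\zeta^n$. The image of the circle $|\zeta|=r$ encloses the area $\pi\sum n|b_n|^2r^{2n}$. This area is non-negative for $r=\rho$ and equals $\pi a$ for $r=1/\rho$. For the sums $B_\pm=\sum_{n\ge1}n|b_{\pm n}|^2\rho^{-2n}$ we deduce that $B_-\le\rho^4B_+$ and $(1-\rho^8)B_+\le a$. By the Cauchy--Schwarz inequality, on $|\zeta|=e^\varepsilon$ we have
\begin{align*}
|\log w(\psi(\zeta))-b_0|&\le\Bigl(B_+\log\frac1{1-\rho^2e^{2\varepsilon}}\Bigr)^{1/2}+\Bigl(B_-\log\frac1{1-\rho^2e^{-2\varepsilon}}\Bigr)^{1/2}\\
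&\le(0.2198+0.0055)\sqrt{B_+}\le\eta\sqrt a.
\end{align*}
By the maximum principle, $|\log w-b_0|\le\eta\sqrt a$ on all of $E$.
\end{proof}

\subsection{Choice of the discs}

\begin{lemma}\label{lemAvoid}
Let $H$ be a Schottky group of rank $2$ with $\lambda(H)\ge4.9$. Let $(U_j,E_j)$ be one or two collared pairs such that $\overline{U_j}\subset\Omega(H)$ and the sets $hU_j$, for all $h\in H$ and all $j$, are pairwise disjoint. Then $H$ has a system of discs whose boundary circles miss all the sets $hE_j$.
\end{lemma}
\begin{proof}
We use the notation of Subsection~\ref{subsec:Long} and call the sets $hE_j$ \emph{holes}. The two pairs of circles are chosen one after the other, each time among the level circles of a primitive element.

\emph{The first circle.} Let $J\subset\RR/\ell\ZZ$ be the set of points at distance at least $0.62$ from both $\log|P|$ and $\log|P'|$. Its measure is at least $\ell-2.48$. For $u\in J$ the circle $|z|=e^u$ lies in the set $F$ of~\eqref{eqF}.

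Enumerate the $\langle\gamma\rangle$-orbits of holes by an index $i$. Let $\pi a_i$ be the $\gamma$-area of the corresponding domain $hU_j$, and let $I_i\subset\RR/\ell\ZZ$ be the set of values of $\log|z|$ on the hole. Since the domains are disjoint, $\sum a_i\le2\ell$. By Lemma~\ref{lemWidth}, $I_i$ is the image of a real interval of length at most $2\eta\sqrt{a_i}$. Put $\delta=0.62-0.336=0.284$ and note that
\[
2\eta\sqrt{a_i}\le\eta^2a_i/\delta+\delta.
\]

If a hole is not contained in $F$, then it meets some $D_x$. In this case either $I_i$ misses $J$, or the real interval contains a subinterval of length $\delta$ that projects outside $J$. Either way, $I_i\cap J$ has measure at most $\eta^2a_i/\delta$. At most two orbits of holes are contained in $F$, because $hF\cap F=\emptyset$ for $h\notin\langle\gamma\rangle$. Therefore the measure of $J\cap\bigcup I_i$ is at most
\[
2\eta^2\ell/\delta+2\delta\le0.36\,\ell+0.568<\ell-2.48,
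\]
where the last inequality holds since $\ell\ge4.9$. So there is $u\in J$ such that the circle $C=\{|z|=e^u\}$ misses all holes. We normalize $A$ so that~\eqref{eqSystem} is a system of discs for this value of $u$.

\emph{The second circle.} Let $\alpha$ be a fixed point of $A$, and put $s=\log|\alpha|-u$. Lemma~\ref{lemDiscs}~\ref{Diii},~\ref{Div} and the definition of $J$ give $0.55\le s\le\ell-0.55$. The oscillation of $\log|z-\alpha|$ on $G$ equals $\log\coth(s/2)$, and the oscillation of $\log|1-\alpha/z|$ on $G'$ equals $\log\coth((\ell-s)/2)$. The sum of these two quantities is convex in $s$. Adding the contributions of both fixed points, we find that the $A$-widths of $G$ and $G'$ sum to at most
\[
2\,(\log\coth0.275+\log\coth2.175)<2.69.
\]

The discs $A^nG$ and $A^nG'$, $n\in\ZZ$, are pairwise disjoint. Let $O$ be the complement of these discs and of the fixed points of $A$. Since~\eqref{eqSystem} is a system of discs, $hO\cap O=\emptyset$ for $h\in H\setminus\langle A\rangle$. A hole is connected and misses all $H$-translates of $C$. So it lies either in one of the discs $A^nG,A^nG'$ or in $O$, and at most two $\langle A\rangle$-orbits of holes lie in $O$. The $A$-areas of the two corresponding domains $hU_j$ sum to at most $2\pi\ell(A)$. By Lemma~\ref{lemWidth}, the $A$-widths of these holes sum to at most $4\eta\sqrt{\ell(A)}$. Since $\ell(A)\ge4.9$, we have
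\[
2.69+4\eta\sqrt{\ell(A)}<\ell(A).
\]
Hence some level circle $C'$ of $A$ misses all the discs $A^nG,A^nG'$ and all holes.

The ring between $C'$ and $AC'$ contains exactly one disc $A^mG$ and exactly one disc $A^nG'$. Together with the two discs complementary to the ring, they form a system of discs for the basis $A$, $A^n\gamma A^{-m}$ of $H$. The four boundary circles are $H$-translates of $C$ and $C'$, so they miss all holes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thGenusThree}]
Let $\Gamma=\langle h_1,h_2,h_3\rangle$ and $H=\langle h_1,h_2\rangle$ be given by Proposition~\ref{propMarking}. Let $D_j,D_j'$ be the Jordan domains paired by $h_j$, whose boundaries lie over $\alpha_j$.

Suppose that~\ref{caseA} holds. Lift $R$ to an embedding $\psi$ into $\Omega(\Gamma)$ that takes the core to $\partial D_3$. Replacing $\zeta$ by $1/\zeta$ if necessary, we may assume that the half $|\zeta|>1$ is mapped outside $D_3$. Let $(U_1,E_1)$ and $(U_2,E_2)$ be the collared pairs of $\psi(\zeta)$ and $h_3^{-1}\psi(1/\zeta)$. The domains $U_1,U_2$ are obtained by attaching the two halves of $R$ to $D_3$ and $D_3'$. Since $\alpha_1$ and $\alpha_2$ miss $R$, their closures are disjoint and lie in the interior of the tile of $H$. So Lemma~\ref{lemAvoid} applies to these pairs.

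Let $\Sigma$ be the circle given by Lemma~\ref{lemCircle} for $\psi$. It bounds a disc $\Delta_1\subset E_1$, and $h_3^{-1}\Sigma$ bounds a disc $\Delta_2\subset E_2$. The transformation $h_3$ maps the complement of $\Delta_2$ onto the interior of $\Delta_1$. Take the system of four discs for $H$ from Lemma~\ref{lemAvoid}. Its circles miss all $H$-translates of $\Delta_1$ and $\Delta_2$. Therefore the interior of its tile contains translates $f_1\Delta_1$ and $f_2\Delta_2$ with $f_1,f_2\in H$. These two discs are disjoint and are paired by $f_1h_3f_2^{-1}$, which generates $\Gamma$ together with $H$. We have obtained a system of six discs for $\Gamma$.

Suppose now that~\ref{caseB} holds. Lift $R$ to an embedding $\psi$ into the tile of $\Gamma$. The ring $\psi(R)$ separates $D_3,D_3'$ from the other four domains, and we may assume that these four lie on the side $|\zeta|=1/\rho$. Let $(U_1,E_1)$ and $(U_2,E_2)$ be the collared pairs of $\psi(\zeta)$ and $\psi(1/\zeta)$. Then $\overline{U_1}$ lies in the interior of the tile of $H$, and $\overline{U_2}$ lies in the interior of the tile of $\langle h_3\rangle$. The circle of Lemma~\ref{lemCircle} divides the sphere into discs $\Delta_1\subset E_1$ and $\Delta_2\subset E_2$.

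Apply Lemma~\ref{lemAvoid} to the single pair $(U_1,E_1)$. After moving the resulting system by an element of $H$, we may assume that the interior of its tile contains $\Delta_1$. Its four discs then lie in the interior of $\Delta_2$. By Lemma~\ref{lemWidth}, the $h_3$-width of $\Delta_2$ is at most $2\eta\sqrt{2\ell(h_3)}<\ell(h_3)$. So $\Delta_2$ lies strictly between a level circle of $h_3$ and its image under $h_3$. These two circles bound discs that are paired by $h_3$ and lie in the interior of $\Delta_1$. Again we have a system of six discs for $\Gamma$.
\end{proof}

\begin{remarks}\hfill
\begin{enumerate}[label=\arabic*.]
\item The inequalities in Lemma~\ref{lemAvoid} leave room for two collared pairs but not for four. For this reason the proof does not extend to genus 4.
\item By Theorem~\ref{thGenusTwo}, every surface of genus 2 has a classical uniformization for which the series $\sum_h|h'(z)|^p$ converges for all $p\ge1/3$. We have not proved a corresponding bound for the group of Theorem~\ref{thGenusThree}.
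\end{enumerate}
\end{remarks}

\end{document}
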